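\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[mathscr]{eucal}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{future}{Future directions}
\newtheorem*{conventions}{Conventions}
\numberwithin{equation}{section}

\newcommand{\define}[1]{{\bfseries\itshape #1}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sZ}{\mathscr{Z}}
\newcommand{\ee}{\mathbf{e}}
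\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\ddbar}{\sqrt{-1}\,\partial\bar\partial}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Nakano positivity and parliaments of polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14M25; 14J60, 32L05, 32L20}

\begin{abstract}
We determine which torus-equivariant vector bundles on a smooth projective toric variety admit a Nakano positive Hermitian metric. Such a metric exists if and only if an explicit finite list of cohomology groups vanishes, and if and only if a perturbation of the parliament of polytopes splits locally and has exactly the expected corners. On projective space, this is a converse to Nakano's vanishing theorem for toric vector bundles.
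\end{abstract}

\maketitle

\section{Overview of Results}

\noindent
Kodaira's embedding theorem says that the existence of a positively curved metric on a line bundle is an algebraic property. In higher rank, the curvature condition that yields the analogue of Kodaira vanishing is Nakano positivity \cite{Nak}. On a curve, it is equivalent to ampleness \cite{Ume}. In higher dimensions, the standard ways to produce a Nakano positive metric use a twist by the determinant or a direct image \cite{DS, Ber}, and the characterization by $L^2$-estimates in \cite{DNWZ} concerns a metric that has already been chosen. Even the weaker condition of Griffiths is not equivalent to ampleness \cite{DX}. In this paper, we solve the existence problem for Nakano positive metrics on toric vector bundles, in every rank and dimension.

Let $X$ be a smooth projective toric variety of dimension $d$ over $\CC$, with fan $\Sigma$, character lattice $M$, primitive ray generators $\vv_1, \dotsc, \vv_n$, and invariant prime divisors $D_1, \dotsc, D_n$. A toric vector bundle $\cE$ of rank $r$ is encoded by $n$ decreasing filtrations $E^i(j)$ of a vector space $E \cong \CC^r$. Di~Rocco, Jabbusch, and Smith \cite{DJS} attach to it a collection of polytopes, called its parliament. We need to move the facets of these polytopes by real amounts. For an $\RR$-divisor $D = \sum_i \delta_i D_i$, the \define{parliament of} $\cE\langle -D \rangle$ consists of the polytopes
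\[
  P_\ee := \bigl\{ \uu \in M_\RR : \langle \uu, \vv_i \rangle \leq \max\bigl( j \in \ZZ : \ee \in E^i(j) \bigr) - \delta_i \text{ for all $i$} \bigr\} \, , \qquad 0 \neq \ee \in E \, .
\]
We call $D$ \define{generic} when the hyperplanes appearing here meet transversally.

The condition that matters is a form of convexity for the parliament as a whole. Near any given point, the parliament should be accounted for by polytopes whose indices are linearly independent. Moreover, the only vertices seen in these local descriptions should be the ones that global generation demands, namely $r$ for each maximal cone. We call such a parliament \define{unbroken}; see Definition~\ref{def:unbroken}.

To state the main result, let $\pi_m \colon X \to X$ be the toric Frobenius morphism, which extends the $m$-th power map of the torus. Let $\sZ$ be the finite set of line bundles whose class in $\Pic(X)_\RR$ has the form $-\sum_i x_i [D_i]$ with $0 \leq x_i \leq 1$.

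\begin{theorem}
\label{thm:main}
For a toric vector bundle $\cE$ on $X$, the following are equivalent.
\begin{enumerate}
\item[\upshape (a)] The bundle $\cE$ admits a smooth Nakano positive Hermitian metric.
\item[\upshape (b)] For every line bundle $\cL$, we have $H^q(X, \pi_m^*\cE \otimes \cL) = 0$ for all $q > 0$ and $m \gg 0$.
\item[\upshape (c)] We have $H^q(X, \cE \otimes \cL) = 0$ for all $q > 0$ and all $\cL \in \sZ$.
\item[\upshape (d)] The parliament of $\cE\langle -D \rangle$ is unbroken for some generic ample $D$.
\end{enumerate}
When these hold, the parliament is unbroken for every generic $D$ with sufficiently small coefficients, and the metric can be chosen invariant under the compact torus.
\end{theorem}

\noindent
Condition~(b) is the toric counterpart of Arapura's Frobenius ampleness, and on projective space condition~(c) is his criterion for that property \cite{Ara}. The implications (a)~$\Rightarrow$~(b)~$\Rightarrow$~(c) use standard methods and hold for all vector bundles. The substance of the theorem is the passage from vanishing back to curvature. On projective space, it takes the following form.

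\begin{corollary}
\label{cor:projective}
A toric vector bundle $\cE$ on $\PP^d$ admits a Nakano positive metric if and only if $H^q\bigl( \PP^d, K_{\PP^d} \otimes \cE(j) \bigr) = 0$ for all $q > 0$ and all $j \geq 0$.
\end{corollary}

Nakano positivity therefore acquires several properties that are not visible from its definition.

\begin{corollary}
\label{cor:formal}
For toric vector bundles on $X$, the following hold.
\begin{enumerate}
\item[\upshape (i)] Nakano positivity is Zariski open in algebraic families, is preserved by all automorphisms of $\CC$, and is decidable for bundles defined over $\overline{\QQ}$.
\item[\upshape (ii)] If $0 \to \cE_k \to \dotsb \to \cE_0 \to \cE \to 0$ is exact and $\cE_0, \dotsc, \cE_k$ are Nakano positive, then so is $\cE$. Only $\cE$ needs to be toric.
\item[\upshape (iii)] For each $m \geq 1$, the bundle $\cE$ is Nakano positive if and only if $\pi_m^*\cE$ is.
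\end{enumerate}
\end{corollary}

The introduction of \cite{DJS} ends by asking for hypotheses on a parliament that force the higher cohomology to vanish. Ampleness and global generation do not suffice; see Examples~4.9--4.10 in \cite{HMP} and Example~5.5 in \cite{DJS}. Nor does positivity of the individual polytopes; see Example~10.5 in \cite{Nod}. Altmann, Hochenegger, and Witt compute the cohomology through constructible sheaves \cite{AHW1} and give a sufficient condition for vanishing that extends one of Perlman and Smith \cite{AHW2}. Our answer is necessary as well as sufficient once real weights are allowed. The \v{C}ech complex computing $H^q(X,\cE)_\uu$ makes sense for $\cE\langle -D \rangle$ and every $\uu \in M_\RR$; see Section~\ref{sec:background}. We call $\cE\langle -D \rangle$ \define{totally acyclic} if none of these complexes has cohomology in positive degree.

\begin{theorem}
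\label{thm:vanishing}
For any generic $D$, the twist $\cE\langle -D \rangle$ is totally acyclic if and only if its parliament is unbroken. In particular, if the parliament is unbroken for some generic $D$ with $-1 < \delta_i \leq 0$ for all $i$, then $H^q(X,\cE) = 0$ for all $q > 0$.
\end{theorem}

The metric is found in three steps. Section~\ref{sec:unbroken} deduces the local structure of the parliament from vanishing. Section~\ref{sec:nearest} shows that the distance from any point to an unbroken parliament has exactly $r$ local minima, and that the vectors indexing them form a basis of $E$. Each such basis gives a diagonal metric with convex weights. Section~\ref{sec:metric} stretches these metrics by a large factor $\Lambda$ and adds them using cutoff functions. This loses curvature of order $\Lambda^{-3/2}$, whereas the ample divisor $D$ supplies curvature of order $\Lambda^{-1}$.

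Our use of real weights and Morse theory is modelled on the coherent-constructible correspondence \cite{Bon, FLTZ}, although we need none of its results. The families of filtrations in Section~\ref{sec:nearest} are non-homogeneous relatives of the piecewise linear maps to buildings in \cite{KM}. Invariant Nakano positive metrics on a torus are the log-concave matrix-valued functions studied in \cite{Rau}.

\begin{future}
Our construction uses equivariance in an essential way, and it says nothing about other bundles satisfying~(c). It also uses strict positivity. Does every totally acyclic toric vector bundle have a Nakano semipositive metric? One would also like a polyhedral description of Demailly's intermediate conditions, which ask for positivity only on tensors of bounded rank.
\end{future}

\begin{conventions}
All divisors are torus-invariant and $d \geq 1$. We write $N$ for the lattice dual to $M$, write $\Sigma(d)$ for the set of maximal cones, and write $i \in \sigma$ when $\vv_i \in \sigma$. A basis \define{splits} a filtration if each member of the filtration is spanned by basis vectors. Unlike \cite{DJS}, we let every nonzero vector index a polytope; only finitely many distinct polytopes arise.
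\end{conventions}

\section{Background on Filtrations and Curvature}
\label{sec:background}

\noindent
This section fixes the notation for real twists and records two facts about Hermitian metrics.

By Klyachko's classification \cite{Kly}, a toric vector bundle $\cE$ is given by separated exhaustive decreasing filtrations $\{E^i(j)\}_{j \in \ZZ}$ such that, for each cone $\sigma$, one basis of $E$ splits all those with $i \in \sigma$. Over the dense torus $T$, the bundle is trivial with fibre $E$, and
\begin{equation}
\label{eq:sections}
  H^0(U_\sigma, \cE) = \bigoplus_{\uu \in M} \Bigl( \, \bigcap_{i \in \sigma} E^i(\langle \uu, \vv_i \rangle) \Bigr) \otimes \chi^{-\uu} \, .
\end{equation}
For $x \in \RR$, set $E^i(x) := E^i(\lceil x \rceil)$. The filtrations of $\pi_m^*\cE$ are then $E^i(x/m)$. For $D = \sum_i \delta_i D_i$, the symbol $\cE\langle -D \rangle$ denotes the collection of filtrations
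\[
  F^i(x) := E^i(x + \delta_i) \, .
\]
When $D$ is integral, these are the filtrations of $\cE \otimes \cO_X(-D)$. For $\uu \in M_\RR$ and $0 \neq \ee \in E$, put
\[
  V_\uu := \bigcap_{i=1}^n F^i(\langle \uu, \vv_i \rangle) \, , \qquad
  V_\uu^\sigma := \bigcap_{i \in \sigma} F^i(\langle \uu, \vv_i \rangle) \, , \qquad
  a_i(\ee) := \max \{ x : \ee \in F^i(x) \} \, .
\]
Thus, $\uu \in P_\ee$ if and only if $\ee \in V_\uu$. In this case, the index $i$ is \define{tight} for $(\uu,\ee)$ if $\langle \uu, \vv_i \rangle = a_i(\ee)$. We have $V_{\uu'} \subseteq V_\uu$ for all $\uu'$ near $\uu$, and the set $K := \{ \uu : V_\uu \neq 0 \}$ is compact.

Let $C^\bullet(\uu)$ be the alternating \v{C}ech complex for the cover $\{ U_\sigma \}_{\sigma \in \Sigma(d)}$ in which an intersection $U_\tau$ is assigned the space $V_\uu^\tau$. Its zeroth cohomology is $V_\uu$. By \eqref{eq:sections}, its cohomology is the weight-zero part of the cohomology of a twist of $\cE$:
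\begin{equation}
\label{eq:cech}
  H^q\bigl( C^\bullet(\uu) \bigr) = H^q\Bigl( X, \cE \otimes \cO_X\bigl( - \textstyle\sum_i \lceil \langle \uu, \vv_i \rangle + \delta_i \rceil D_i \bigr) \Bigr)_{\mathbf{0}} \, .
\end{equation}
The twist $\cE\langle -D \rangle$ is totally acyclic when these groups vanish for all $q > 0$ and all $\uu \in M_\RR$.

Let $S(\uu)$ be the set of indices $i$ such that $\langle \uu, \vv_i \rangle = a_i(\ee)$ for some nonzero $\ee \in E$. The divisor $D$ is generic when $\{ \vv_i : i \in S(\uu) \}$ is linearly independent for every $\uu$. This excludes finitely many hyperplanes in the space of divisors. For generic $D$ and $I \subseteq S(\uu)$, choose a point $\uu_I$ very close to $\uu$ such that $\langle \uu_I - \uu, \vv_i \rangle$ is positive for $i \in I$ and zero for $i \in S(\uu) \setminus I$. We have $S(\uu_I) = S(\uu) \setminus I$, and every point near $\uu$ determines the same subspaces as one of the $\uu_I$. Set
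\[
  G_\uu := V_\uu \Big/ \sum_{i \in S(\uu)} V_{\uu_{\{i\}}} \, .
\]

We turn to metrics. Suppose that a Hermitian metric $h$ has matrix $H$ in a holomorphic frame, and let subscripts on $H$ denote derivatives in holomorphic coordinates $w_a$. The curvature of $h$ is the Hermitian form on $T_X \otimes \cE$ whose value at $\zeta = \sum_a \partial/\partial w_a \otimes x_a$ is
\begin{equation}
\label{eq:curvature}
  \Theta_h(\zeta) = - \sum_{a,b} x_b^* H_{a \bar b} \, x_a + \Bigl\| H^{-1} \sum_a H_a x_a \Bigr\|_h^2 \, .
\end{equation}
The metric is \define{Nakano positive} if $\Theta_h$ is positive definite everywhere. Identifying real $(1,1)$-forms with Hermitian forms, we have $\Theta_{h \exp(-f)} = \exp(-f) (\Theta_h + \ddbar f \otimes h)$. Nakano's theorem states that $H^q(X, K_X \otimes \cE) = 0$ for $q > 0$ whenever $\cE$ has such a metric \cite{Nak}.

On $T$, we use the coordinate $w \in N_\CC$ defined by $\chi^\uu = \exp(-\langle \uu, w \rangle)$, and we set $t := w + \bar w \in N_\RR$. For a function $f(t)$, the form $\ddbar f$ is the Hermitian extension to $N_\CC$ of the real Hessian, and $\partial f$ is the complex-linear extension of $df$. The next inequality lets us estimate the curvature of a sum one term at a time.

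\begin{lemma}
\label{lem:sum}
Let $h = \sum_l \theta_l \exp(-f_l) \, |\lambda_l|^2$ be a metric on $T \times E$, where the sum is finite, $\lambda_l \in E^*$, the functions $\theta_l(t) \in [0,1]$ are smooth, and the functions $f_l(t)$ are smooth and convex. For $\zeta \in N_\CC \otimes E$, set $\xi_l := (\mathrm{id} \otimes \lambda_l)(\zeta) \in N_\CC$. For every $z \in E$, we have
\[
  \Theta_h(\zeta) \geq - \sum_l \exp(-f_l) \Bigl( |\Hess \theta_l(\xi_l)| + |d\theta_l(\xi_l)|^2 + 2 \, |df_l(\xi_l) + \lambda_l(z)|^2 \Bigr) \, ,
\]
where the sum is over those $l$ with $t \in \supp \theta_l$.
\end{lemma}

\begin{proof}
Applying $\|y\|^2 \geq 2 \operatorname{Re} \langle y, z \rangle - \|z\|^2$ to the last term in \eqref{eq:curvature} gives
\[
  \Theta_h(\zeta) \geq - \sum_{a,b} x_b^* H_{a \bar b} \, x_a + 2 \operatorname{Re} \sum_a z^* H_a x_a - z^* H z \, .
\]
The right side is linear in $H$. With $b_l := df_l(\xi_l) + \lambda_l(z)$, the $l$-th summand contributes
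\[
  \exp(-f_l) \Bigl( \theta_l \Hess f_l(\xi_l) - \Hess \theta_l(\xi_l) + 2 \operatorname{Re} \bigl( d\theta_l(\xi_l) \, \overline{b_l} \bigr) - \theta_l |b_l|^2 \Bigr) \, .
\]
This vanishes off $\supp \theta_l$, and the bound follows because $\Hess f_l \geq 0$.
\end{proof}

Our metrics will first appear with a scalar factor that is merely continuous along the boundary. Richberg's method \cite{Ric} smooths this factor.

\begin{lemma}
\label{lem:richberg}
Let $h$ be a smooth metric on $\cE$, let $\omega$ be a K\"ahler form, and let $f$ be a continuous function on $X$ that is smooth on $T$. If $\Theta_h + \ddbar f \otimes h \geq \gamma \, \omega \otimes h$ on $T$ for some $\gamma > 0$, then $h \exp(-\tilde f)$ is Nakano positive for some smooth function $\tilde f$ on $X$.
\end{lemma}

\begin{proof}
On $T$, we have $\ddbar f \geq -C\omega$ for some constant $C$. Since $f$ is continuous, the same inequality of currents holds on $X$. The part of $\ddbar f$ carried by $X \setminus T$ is thus nonnegative, so the assumed inequality holds on $X$ in the sense of measures.

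Cover $X$ by finitely many coordinate balls $W_k$ so small that the coefficients of $\omega$, and those of $\Theta_h$ in a smooth unitary frame, are nearly constant near each $\overline{W_k}$. The convolutions $f_k$ of $f$ then satisfy the inequality on $W_k$ with $\gamma/2$ in place of $\gamma$. Choose smooth functions $\beta_k$ that equal $-1$ near $\partial W_k$ and equal $1$ on smaller balls that still cover $X$. For small $\varepsilon > 0$, each $f_k + \varepsilon \beta_k$ satisfies the inequality with $\gamma/4$, and we may arrange that $|f_k - f| < \varepsilon/4$. Let $\tilde f$ be the regularized maximum of these functions, with regularization parameter $\varepsilon/4$; see Section~I.5.E in \cite{Dem}. The $k$-th function plays no role near $\partial W_k$, so $\tilde f$ is smooth. At each point, $\ddbar \tilde f$ is a convex combination of the forms $\ddbar (f_k + \varepsilon \beta_k)$ plus a nonnegative form. Hence, $\tilde f$ also satisfies the inequality with $\gamma/4$.
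\end{proof}

\section{From Curvature to Vanishing}
\label{sec:frobenius}

\noindent
We begin with the easy implications in Theorem~\ref{thm:main}.

\begin{proposition}
\label{pro:easy}
For any vector bundle $\cE$ on $X$, we have {\upshape (a)} $\Rightarrow$ {\upshape (b)} $\Rightarrow$ {\upshape (c)}. If $\cE$ is toric and satisfies~{\upshape (c)}, then $\cE\langle -D \rangle$ is totally acyclic for every $D$ with sufficiently small coefficients.
\end{proposition}

\begin{proof}
Assume~(a). By compactness, we have $\Theta_h \geq \omega \otimes h$ for some K\"ahler form $\omega$. Since $\pi_m^*$ acts on $H^2(X,\RR)$ as multiplication by $m$, there is a smooth function $f$ with $\pi_m^*\omega + \ddbar f = m\omega$. The metric $h_m := \exp(-f) \, \pi_m^*h$ satisfies
\begin{equation}
\label{eq:pullback}
  \Theta_{h_m} \geq m \, \omega \otimes h_m \, .
\end{equation}
For a fixed $\cL$ and $m \gg 0$, the bundle $\pi_m^*\cE \otimes \cL \otimes K_X^{-1}$ is therefore Nakano positive, and Nakano's theorem gives~(b).

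Assume~(b), and let $\cO_X(A) \in \sZ$. We can write $\dv \uu = A + \sum_i x_i D_i$ with $\uu \in M_\RR$ and $0 \leq x_i \leq 1$. These conditions define a rational polyhedron, so we may take $\uu \in M_\QQ$. Set $B := -\sum_{x_i = 1} D_i$. Decomposing into characters gives the formula
\[
  (\pi_m)_* \cO_X(B) \cong \bigoplus_{\uu' \in M/mM} \cO_X\bigl( \lfloor (B + \dv \uu')/m \rfloor \bigr) \, ;
\]
compare with \cite{Tho}. When $m\uu \in M$, the summand for $\uu' = m\uu$ is $\cO_X(A)$. By the projection formula, $H^q\bigl( X, \cE(A) \bigr)$ is a summand of $H^q\bigl( X, \pi_m^*\cE \otimes \cO_X(B) \bigr)$. Taking $m$ large and divisible proves~(c).

Finally, the class of the line bundle in \eqref{eq:cech} lies in the translate by $-[D]$ of the compact set $\{ -\sum_i x_i [D_i] : 0 \leq x_i \leq 1 \}$. A lattice point that is sufficiently close to this compact set belongs to it. For small $D$, all of these line bundles thus lie in $\sZ$.
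\end{proof}

\section{Unbroken Parliaments}
\label{sec:unbroken}

\noindent
In this section, we translate total acyclicity into the shape of the parliament. The divisor $D$ is generic throughout.

A \define{local basis} at $\uu \in M_\RR$ is a basis $\sB$ of $V_\uu$ such that
\[
  V_{\uu'} = \Span ( \ee \in \sB : \uu' \in P_\ee )
\]
for all $\uu'$ in an open neighbourhood of $\uu$. The vectors on the right then form a local basis at $\uu'$. Having chosen a local basis at $\uu$, we call a pair $(\uu,\ee)$ a \define{corner} if $\ee$ belongs to this basis and $\uu$ is a vertex of $P_\ee$. The members of a local basis for which all of $S(\uu)$ is tight give a basis of $G_\uu$. Hence, the number of corners at $\uu$ is $\dim G_\uu$ when $|S(\uu)| = d$ and zero otherwise. In particular, it does not depend on the local basis.

\begin{definition}
\label{def:unbroken}
The parliament of $\cE\langle -D \rangle$ is \define{unbroken} if the following hold.
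\begin{enumerate}
\item[(U1)] There is a local basis at every point of $M_\RR$.
\item[(U2)] For each $\sigma \in \Sigma(d)$, there is a basis $\ee_1, \dotsc, \ee_r$ of $E$, splitting $F^i$ for all $i \in \sigma$, such that each $P_{\ee_j}$ contains the point $\uu_j$ defined by $\langle \uu_j, \vv_i \rangle = a_i(\ee_j)$ for $i \in \sigma$.
\item[(U3)] The total number of corners is $r \, |\Sigma(d)|$.
\end{enumerate}
\end{definition}

The points $\uu_j$ are the associated characters of $\sigma$, shifted by the twist, and (U2) is the criterion for global generation in Theorem~1.2 of \cite{DJS}. Genericity gives $S(\uu_j) = \sigma$, and the vectors $\ee_j$ with a given character $\uu$ are linearly independent in $G_\uu$. Thus, (U1) and (U2) provide at least $r$ corners with normal cone $\sigma$. Condition~(U3) says that there are exactly $r$ of these for each $\sigma$, and no other corners.

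\begin{example}
\label{exa:tangent}
For the tangent bundle of $\PP^2$, we have $E = N_\CC$, and $E^i(j)$ equals $E$, $\Span(\vv_i)$, or $0$ according as $j \leq 0$, $j = 1$, or $j \geq 2$. Take $D = \delta (D_1 + D_2 + D_3)$ with $\delta$ small and nonzero, so that
\[
  P_{\vv_i} = \{ \uu : \langle \uu, \vv_i \rangle \leq 1 - \delta \text{ and } \langle \uu, \vv_k \rangle \leq -\delta \text{ for $k \neq i$} \} \, .
\]
For $\delta > 0$, these three triangles are disjoint. They give nine corners rather than six, so the parliament is broken. For $\delta < 0$, they overlap in a small central triangle on which $V_\uu = E$. At the vertex of $P_{\vv_1}$ lying in this central triangle, the set $\{ \vv_2, \vv_3 \}$ is a local basis, and each of its members has only one tight index. This vertex is therefore not a corner. Six corners remain, and the parliament is unbroken. This agrees with the classical fact that the tangent bundle of $\PP^2$ is Nakano semipositive but not Nakano positive. \hfill $\Diamond$
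\end{example}

\begin{example}
Example~4.4 in \cite{DJS} is an ample and globally generated bundle of rank two on a Hirzebruch surface. Its parliament consists of two quadrilaterals and a triangle, which are pairwise disjoint. After any small generic twist, there are eleven corners rather than eight. By Theorem~\ref{thm:main}, this count alone shows that the bundle is not Nakano positive. \hfill $\Diamond$
\end{example}

\begin{proposition}
\label{pro:unbroken}
If $\cE\langle -D \rangle$ is totally acyclic, then its parliament is unbroken.
\end{proposition}

\begin{proof}
Fix $\uu$ and write $S = S(\uu)$. For $I \subseteq J \subseteq S$, we have $C^\bullet(\uu_J) \subseteq C^\bullet(\uu_I)$. With the usual signs, these inclusions form a double complex whose term in bidegree $(-p,q)$ is $\bigoplus_{|I| = p} C^q(\uu_I)$. We compute its total cohomology in two ways.

First, total acyclicity shows that it is the cohomology of the complex
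\begin{equation}
\label{eq:koszul}
  \dotsb \longrightarrow \bigoplus_{|I| = 2} V_{\uu_I} \longrightarrow \bigoplus_{|I| = 1} V_{\uu_I} \longrightarrow V_\uu \, ,
\end{equation}
which lives in nonpositive degrees and has cohomology $G_\uu$ in degree zero.

Second, consider a cone $\tau$ and a basis splitting $F^i$ for $i \in \tau$. For a basis vector $\ee \in V^\tau_\uu$, let $S' := \{ i \in \tau : a_i(\ee) = \langle \uu, \vv_i \rangle \} \subseteq S$. We have $\ee \in V^\tau_{\uu_I}$ if and only if $I \subseteq S \setminus S'$. Hence, $\ee$ contributes to its row the augmented chain complex of the simplex on $S \setminus S'$, which is exact unless $S' = S$. It follows that the rows have cohomology only at $p = 0$, where the term for $\tau$ is
\[
  G^\tau_\uu := V^\tau_\uu \Big/ \sum_{i \in S} V^\tau_{\uu_{\{i\}}} \, ,
\]
and that $G^\tau_\uu = 0$ unless $S \subseteq \tau$. In particular, the total cohomology lives in nonnegative degrees.

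Comparing the two computations, we see that \eqref{eq:koszul} is a resolution of $G_\uu$. Moreover, $G_\uu = 0$ unless $S$ spans a cone of $\Sigma$. If $S$ spans a maximal cone $\sigma$, then only one term of the \v{C}ech complex survives, and the natural map $G_\uu \to G^\sigma_\uu$ is an isomorphism.

To prove (U1), apply the resolution at each $\uu_I$ to obtain
\[
  \dim G_{\uu_I} = \sum_{I \subseteq J \subseteq S} (-1)^{|J \setminus I|} \dim V_{\uu_J} \, , \qquad \text{whence} \qquad \sum_{I \subseteq S} \dim G_{\uu_I} = \dim V_\uu \, .
\]
For each $I$, lift a basis of $G_{\uu_I}$ to $V_{\uu_I}$. By descending induction on $I$, the lifts belonging to the sets $J \supseteq I$ span $V_{\uu_I}$. By the dimension count, all the lifts together are a basis of $V_\uu$, so they form a local basis.

The dimension of $G^\sigma_\uu$ is the multiplicity of $\uu$ as an associated character of $\sigma$, so (U3) holds. For (U2), start with any basis $\ee'_1, \dotsc, \ee'_r$ splitting the filtrations for $\sigma$, and let $\uu_1, \dotsc, \uu_r$ be its characters. Since $V_{\uu_j}$ surjects onto $G^\sigma_{\uu_j}$, some $\ee_j \in V_{\uu_j}$ has the same image as $\ee'_j$. The difference $\ee_j - \ee'_j$ involves only those $\ee'_k$ with $a_i(\ee'_k) \geq a_i(\ee'_j)$ for all $i \in \sigma$ and with strict inequality for some $i$. This change of basis is unitriangular and preserves the filtrations for $\sigma$, so $\ee_1, \dotsc, \ee_r$ is the required basis.
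\end{proof}

\section{Nearest Points}
\label{sec:nearest}

\noindent
Every point has a unique nearest point in a convex polytope. This section establishes the rank-$r$ analogue. We assume throughout that $D$ is generic and that the parliament of $\cE\langle -D \rangle$ is unbroken.

\begin{lemma}
\label{lem:cone}
If $\ee$ belongs to a local basis at $\uu$, then the set $I$ of tight indices for $(\uu,\ee)$ spans a cone of $\Sigma$.
\end{lemma}

\begin{proof}
Let $A$ be the affine space through $\uu$ on which $\vv_i$ is constant for all $i \in I$. Let $Z$ consist of those $\uu' \in A$ with $V_{\uu'} \neq \sum_{i \in I} V_{\uu'_{\{i\}}}$. Equivalently, all of $I$ is tight for some member of a local basis at $\uu'$. Near any point of $A$, the set $Z$ is thus a union of faces of polytopes indexed by a local basis at that point. It follows that $Z$ is closed, and it is bounded and contains $\uu$. A point of $Z$ with maximal Euclidean norm is a vertex of one of these faces. It therefore gives a corner for which $I$ is tight, and the tight indices of a corner span a maximal cone.
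\end{proof}

Fix an inner product, and use it to identify $M_\RR$ with $N_\RR$. For $s \in N_\RR$, set
\[
  g_s(\uu) := \langle \uu, s \rangle - \tfrac{1}{2} |\uu|^2 = \tfrac{1}{2} |s|^2 - \tfrac{1}{2} |\uu - s|^2 \, .
\]
When $P_\ee \neq \varnothing$, let $p_\ee(s)$ be the point of $P_\ee$ nearest to $s$, and put
\[
  \varphi_\ee(s) := \max_{\uu \in P_\ee} g_s(\uu) = g_s\bigl( p_\ee(s) \bigr) \, .
\]
The map $p_\ee$ is continuous, and $\varphi_\ee$ is convex and Lipschitz with gradient $p_\ee$. For $\uu \in P_\ee$, we have
\begin{equation}
\label{eq:kkt}
  p_\ee(s) = \uu \quad \Longleftrightarrow \quad s - \uu \in \pos\bigl( \vv_i : \text{$i$ is tight for $(\uu,\ee)$} \bigr) \, .
\end{equation}

Choose a local basis at every point. A member $\ee$ of the local basis at $\uu$ is \define{critical} for $s$ if $p_\ee(s) = \uu$. The remaining members of that local basis span the sum of the $V_{\uu'}$, taken over all $\uu'$ near $\uu$ with $g_s(\uu') > g_s(\uu)$. Hence, the number of critical vectors at $\uu$ is independent of the choices.

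\begin{proposition}
\label{pro:critical}
For every $s$ and every choice of local bases, there are exactly $r$ critical vectors. They form a basis $\sB$ of $E$ and, for all $c \in \RR$, we have
\begin{equation}
\label{eq:filtration}
  \sum_{g_s(\uu) \geq c} V_\uu = \Span\bigl( \ee \in \sB : \varphi_\ee(s) \geq c \bigr) \, .
\end{equation}
The same basis arises in this way for all $s'$ near $s$.
\end{proposition}

\noindent
We call $\sB$ a \define{critical basis} for $s$.

\begin{proof}
Let $L$ be the span of the critical vectors with $\varphi_\ee(s) \geq c$. It is contained in the left side of \eqref{eq:filtration}. The set of $\uu$ with $g_s(\uu) \geq c$ and $V_\uu \not\subseteq L$ is compact. If it were nonempty, then we could choose $\uu$ in it maximizing $g_s$. The critical members of the local basis at $\uu$ lie in $L$ by definition, and the other members lie in $L$ by maximality. This is a contradiction, so the two sides agree. By (U2), the spaces $V_\uu$ span $E$, so the critical vectors span $E$.

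We next show that their number is finite and locally constant in $s$. For each $\uu$, choose a closed ball $B_\uu$ centred at $\uu$, inside the neighbourhood where the local basis at $\uu$ is valid. Take it so small that, for each $\ee$ in this basis, the point $p_\ee(s)$ either equals $\uu$ or lies outside $B_\uu$. No point of $B_\uu$ other than $\uu$ then carries a critical vector. Finitely many of these balls cover $K$, and each point carrying a critical vector is the centre of one of them and lies in no other. Let $s'$ be close to $s$, and let $\ee$ be in the local basis at one of these centres $\uu$. If $\ee$ is not critical for $s$, then $p_\ee(s') \notin B_\uu$. If it is critical, then $p_\ee(s')$ lies in $B_\uu$ and in no other ball of the cover. Using the local bases induced from the centres, we obtain the same critical vectors for $s'$ as for $s$.

It remains to count them for one $s$. Take a large multiple of a vector that lies in the interior of a maximal cone $\sigma$ and in no proper subspace spanned by rays. For all $\uu \in K$, the vector $s - \uu$ has the same two properties. By \eqref{eq:kkt}, the critical vectors come precisely from the corners with normal cone $\sigma$. There are $r$ of these, and $r$ vectors that span $E$ form a basis.
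\end{proof}

Since $\ee \in V_{p_\ee(s)}$, equation \eqref{eq:filtration} lets us compare two critical bases $\sB$ and $\sB'$ for the same $s$:
\begin{equation}
\label{eq:compare}
  \text{if $\ee' \in \sB'$ occurs in the expansion of $\ee \in \sB$, then $\varphi_{\ee'}(s) \geq \varphi_\ee(s)$.}
\end{equation}

We also need to understand critical bases near infinity. Let $\ell_i \colon N_\RR \to \RR$ be the function that is linear on each cone, equals $1$ at $\vv_i$, and vanishes on the other rays. As $\ell_i$ is Lipschitz and $K$ is compact, there is an $R > 1$ such that $\ell_i(s) \geq R - 1$ implies $\ell_i(s - \uu) > 0$ for all $\uu \in K$ and all $i$.

\begin{lemma}
\label{lem:infinity}
Let $\sB$ be a critical basis for $s$, and suppose that $\ell_i(s) \geq R-1$ for all $i \in I$. For every $s' \in s + \pos(\vv_i : i \in I)$, the basis $\sB$ is critical for $s'$, and $\langle p_\ee(s'), \vv_i \rangle = a_i(\ee)$ for all $\ee \in \sB$ and $i \in I$. Moreover, $\sB$ splits $F^i$ for all $i \in I$.
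\end{lemma}

\begin{proof}
By \eqref{eq:kkt} and Lemma~\ref{lem:cone}, the vector $s - p_\ee(s)$ lies in the cone of $\Sigma$ spanned by the tight indices. For $i \in I$, the function $\ell_i$ is positive on this vector, so $i$ is tight. Hence, \eqref{eq:kkt} gives $p_\ee(s') = p_\ee(s)$. The $r$ members of $\sB$ remain critical for $s'$, and there can be no others.

Fix $i \in I$ and $x \in \RR$. By (U2), the space $F^i(x)$ is the sum of the $V_\uu$ with $\langle \uu, \vv_i \rangle \geq x$. For such a $\uu$ and any $\mu \geq 0$, equation \eqref{eq:filtration} at $s + \mu \vv_i$ places $V_\uu$ in the span of those $\ee \in \sB$ with $\varphi_\ee(s) + \mu \, a_i(\ee) \geq g_s(\uu) + \mu x$. For large $\mu$, this inequality forces $a_i(\ee) \geq x$. Thus, $F^i(x)$ is spanned by members of $\sB$.
\end{proof}

\section{Constructing the Metric}
\label{sec:metric}

\noindent
We now assemble the critical bases into a Hermitian metric.

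\begin{theorem}
\label{thm:metric}
If $D$ is generic and ample and the parliament of $\cE\langle -D \rangle$ is unbroken, then $\cE$ admits a smooth Nakano positive metric that is invariant under the compact torus.
\end{theorem}

\begin{proof}
For a maximal cone $\sigma$, let $t_i$ or $s_i$, where $i \in \sigma$, denote the coordinates of $t$ or $s$ in the basis $\{ \vv_i : i \in \sigma \}$. The affine coordinates on $U_\sigma$ satisfy $|y_i|^2 = \exp(-t_i)$.

\smallskip
\emph{Step 1: a K\"ahler potential.}
Write $D = \sum_k c_k A_k$ with $c_k > 0$ and each $A_k$ integral and very ample. Set $\kappa(t) := \sum_k c_k \log \sum_\uu \exp \langle \uu, t \rangle$, where the inner sum is over the lattice points in the polytope of $A_k$. The function $\kappa - \sum_{i \in \sigma} \delta_i t_i$ extends smoothly to $U_\sigma$, and $\ddbar \kappa$ extends to a K\"ahler form $\omega$ on $X$. We write $\omega_s := \Hess \kappa(s)$. On any set where the coordinates $s_i$ for $\sigma$ are bounded below, $\omega$ is comparable to the Euclidean form of $U_\sigma$, which means that
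\begin{equation}
\label{eq:omega}
  \omega_s(\xi) \asymp \sum_{i \in \sigma} \exp(-s_i) \, |\xi_i|^2 \, .
\end{equation}

\smallskip
\emph{Step 2: a finite atlas of critical bases.}
Fix $\sigma$, and let $s^0$ be a point of the cube $Q_\sigma := \{ s : 0 \leq s_i \leq R \text{ for } i \in \sigma \}$. Put $I := \{ i \in \sigma : s^0_i = R \}$ and $\tau := \pos(\vv_i : i \in I)$. By Proposition~\ref{pro:critical}, there is an open coordinate box $B$ around $s^0$ on which a single basis $\sB$ is critical. After shrinking it, we have $\ell_i \geq R - 1$ on $B$ for $i \in I$, and $s_i < R$ on $B$ for $i \in \sigma \setminus I$. Lemma~\ref{lem:infinity} shows that $\sB$ is critical on $\Omega := B + \tau$, that it splits $F^i$ for $i \in I$, and that $\partial \varphi_\ee / \partial s_i = a_i(\ee)$ on $\Omega$ for $\ee \in \sB$ and $i \in I$.

Choose a smooth function $\theta(s) = \prod_{i \in \sigma} \theta^i(s_i)$ with values in $[0,1]$ such that $\theta(s^0) = 1$, the support of $\theta$ has positive distance from the complement of $\Omega$, and $\theta^i = 1$ on $[R,\infty)$ for $i \in I$. Finitely many of the sets $\{ \theta > 0 \}$ cover $Q_\sigma$. These functions are unchanged when each $s_i$ is replaced by $\min(s_i, R)$, so their maximum has a positive lower bound on all of $\sigma$. Letting $\sigma$ vary, we obtain finitely many data $(\sigma_\alpha, I_\alpha, \tau_\alpha, \Omega_\alpha, \sB_\alpha, \theta_\alpha)$ and a constant $c_0 > 0$ such that $\max_\alpha \theta_\alpha \geq c_0$ on $N_\RR$. For every $\Lambda \geq 1$, the function $\theta_\alpha(t/\Lambda)$ extends to a smooth function on $X$ with compact support in $U_{\tau_\alpha}$.

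Choose $\rho > 0$ so that the $2\rho$-neighbourhood of each $\supp \theta_\alpha$ lies in $\Omega_\alpha$. Let $\eta$ be a function of integral one that is the fourth power of a nonnegative smooth function supported in the ball of radius $\rho$. It satisfies $|\nabla \eta| \leq C \eta^{3/4}$. Here and below, $C$ denotes a positive constant that is independent of the point and of $\Lambda$. The convolution $\psi_\ee := \varphi_\ee * \eta$ is smooth and convex. For $\ee \in \sB_\alpha$, near $\supp \theta_\alpha$, we have
\begin{equation}
\label{eq:affine}
  \psi_\ee(s) = \sum_{i \in I_\alpha} a_i(\ee) \, s_i + \bigl( \text{a smooth function of the $s_i$ with $i \in \sigma_\alpha \setminus I_\alpha$} \bigr) \, .
\end{equation}

\smallskip
\emph{Step 3: the metric.}
Let $\{ \lambda_{\alpha,\ee} \}$ be the basis of $E^*$ dual to $\sB_\alpha$. For $\Lambda \geq 2$, set $f_\ee(t) := \Lambda \psi_\ee(t/\Lambda)$ and
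\[
  h_\Lambda := \sum_\alpha \sum_{\ee \in \sB_\alpha} \theta_\alpha(t/\Lambda) \exp\bigl( -f_\ee(t) \bigr) \, |\lambda_{\alpha,\ee}|^2 \, .
\]
We claim that $h := h_\Lambda \exp(-\kappa)$ extends to a smooth metric on $\cE$. The numbers $b_i(\ee) := a_i(\ee) + \delta_i$ are integers. Since $\sB_\alpha$ splits the filtrations for $\tau_\alpha$, equation \eqref{eq:sections} shows that the sections $\ee \otimes \prod_{i \in I_\alpha} y_i^{-b_i(\ee)}$ form a frame of $\cE$ on $U_{\tau_\alpha}$. In this frame, the $\alpha$-th summand of $h$ is diagonal with entries
\[
  \theta_\alpha(t/\Lambda) \exp\Bigl( -f_\ee(t) - \kappa(t) + \sum_{i \in I_\alpha} b_i(\ee) \, t_i \Bigr) \, .
\]
By \eqref{eq:affine} and Step~1, the exponent is smooth near the support of the cutoff function in $U_{\tau_\alpha}$. Each summand is thus smooth on $X$, and it is positive definite where its cutoff function is positive. At every point of $X$, some cutoff function is at least $c_0$. This proves the claim.

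\smallskip
\emph{Step 4: an estimate on overlaps.}
Suppose that $s \in \supp \theta_\alpha \cap \supp \theta_\beta$, that $\ee \in \sB_\alpha$ and $\ee' \in \sB_\beta$, and that $\lambda_{\beta,\ee'}(\ee) \neq 0$. Set $\Delta := \psi_{\ee'} - \psi_\ee$. We claim that $\Delta(s) \geq 0$ and that, for all $\xi \in N_\CC$,
\begin{equation}
\label{eq:key}
  \exp\bigl( -\Lambda \Delta(s) \bigr) \, |d\Delta_s(\xi)|^2 \leq C \Lambda^{-3/2} \, \omega_s(\xi) \, .
\end{equation}
Both bases are critical on the ball $W$ of radius $\rho$ around $s$. By \eqref{eq:compare}, the Lipschitz function $\Delta_0 := \varphi_{\ee'} - \varphi_\ee$ is nonnegative on $W$. Hence, we have $\Delta(s) \geq 0$, and $\Delta_0 \leq \Delta(s) + C$ on $W$. H\"older's inequality gives
\[
  |\nabla \Delta(s)| \leq C \int_W \Delta_0(s') \, \eta(s - s')^{3/4} \, ds' \leq C \, \Delta(s)^{3/4} \Bigl( \int_W \Delta_0 \Bigr)^{1/4} .
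\]
Using this when $\Delta(s) \leq 1$, and the Lipschitz bound otherwise, we obtain
\begin{equation}
\label{eq:gradient}
  |\nabla \Delta(s)|^2 \leq C \, \Delta(s)^{3/2} \, .
\end{equation}

To compare this with $\omega_s$, put $J := I_\alpha \cap I_\beta$ and use the coordinates of $\sigma_\alpha$. The support of $\theta_\alpha$ lies within a bounded distance of $\tau_\alpha$, and likewise for $\beta$. On the overlap, $\ell_i$ is therefore bounded for $i \notin J$, and each coordinate in either chart differs from the corresponding $\ell_i$ by a bounded amount. For $i \in J$, the number $k_i := a_i(\ee') - a_i(\ee)$ is an integer, and it is nonnegative because $\sB_\beta$ splits $F^i$. By \eqref{eq:affine}, we have $\partial \Delta / \partial s_i = k_i$ for $i \in J$, and $\Delta(s) \geq \sum_{i \in J} k_i s_i - C$. All coordinates are bounded below. Consequently, $s_i \leq \Delta(s) + C$ for every $i \in \sigma_\alpha$ with $\partial \Delta / \partial s_i \neq 0$. Combining this with \eqref{eq:omega} and \eqref{eq:gradient} yields
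\[
  |d\Delta_s(\xi)|^2 \leq C \, \Delta(s)^{3/2} \exp\bigl( \Delta(s) \bigr) \, \omega_s(\xi) \, .
\]
Since $x^{3/2} \exp\bigl( -(\Lambda - 1) x \bigr) \leq C \Lambda^{-3/2}$ for all $x \geq 0$, the claim \eqref{eq:key} follows.

\smallskip
\emph{Step 5: curvature on the torus.}
Fix $t$, put $s := t/\Lambda$, and choose $\alpha$ with $\theta_\alpha(s) \geq c_0$. Write a tensor as $\zeta = \sum_{\ee \in \sB_\alpha} \xi_\ee \otimes \ee$. The differential of $f_\ee$ at $t$ is that of $\psi_\ee$ at $s$. We apply Lemma~\ref{lem:sum} to $h_\Lambda$ with
\[
  z := - \sum_{\ee \in \sB_\alpha} d\psi_\ee(\xi_\ee) \, \ee \, .
\]
For a term $l = (\beta, \ee')$ with $s \in \supp \theta_\beta$, we have
\[
  \xi_l = \sum_{\ee \in \sB_\alpha} \lambda_l(\ee) \, \xi_\ee
  \qquad \text{and} \qquad
  df_l(\xi_l) + \lambda_l(z) = \sum_{\ee \in \sB_\alpha} \lambda_l(\ee) \, (d\psi_{\ee'} - d\psi_\ee)(\xi_\ee) \, .
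\]
Step~4 applies to each $\ee$ that contributes to these sums, and $\exp(-f_{\ee'}) = \exp(-f_\ee) \exp(-\Lambda \Delta)$. Hence, \eqref{eq:key} gives
\[
  \exp(-f_{\ee'}) \, |df_l(\xi_l) + \lambda_l(z)|^2 \leq C \Lambda^{-3/2} \sum_{\ee \in \sB_\alpha} \exp(-f_\ee) \, \omega_s(\xi_\ee) \, .
\]
Because $\theta_\beta$ extends to a smooth function on $X$, we have $|\Hess \theta_\beta(\xi)| + |d\theta_\beta(\xi)|^2 \leq C \omega_s(\xi)$ at $s$. Rescaling multiplies the left side by $\Lambda^{-2}$. As $\Delta \geq 0$, the cutoff terms in Lemma~\ref{lem:sum} obey the last displayed bound too. Finally, $h_\Lambda \geq c_0 \sum_{\ee \in \sB_\alpha} \exp(-f_\ee) |\lambda_{\alpha,\ee}|^2$ at $t$, so we conclude that
\[
  \Theta_{h_\Lambda} \geq - C \Lambda^{-3/2} \, \omega_{t/\Lambda} \otimes h_\Lambda \, .
\]

\smallskip
\emph{Step 6: adding the positivity of $D$.}
The function $\kappa_\Lambda(t) := \Lambda \kappa(t/\Lambda)$ has Hessian $\Lambda^{-1} \omega_{t/\Lambda}$. Fix $\Lambda$ so large that $C \Lambda^{-3/2} \leq (2\Lambda)^{-1}$ for the constant in the last inequality, and set $f := \kappa_\Lambda - \kappa$. Since $h \exp(-f) = h_\Lambda \exp(-\kappa_\Lambda)$, we have
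\[
  \Theta_h + \ddbar f \otimes h \geq (2\Lambda)^{-1} \, \omega_{t/\Lambda} \otimes h \qquad \text{on $T$.}
\]
For $t \in \sigma$, we have $\exp(-t_i/\Lambda) \geq \exp(-t_i)$. By \eqref{eq:omega}, the right side is therefore at least $\gamma \, \omega \otimes h$ for some $\gamma > 0$. On $U_\sigma$, the linear parts of $\kappa_\Lambda$ and $\kappa$ cancel, and what remains is a continuous function of the $|y_i|$. Thus, $f$ extends continuously to $X$, and Lemma~\ref{lem:richberg} provides a Nakano positive metric $h \exp(-\tilde f)$. The metric $h$ is invariant under the compact torus, and the condition $\Theta_h + \ddbar \tilde f \otimes h > 0$ is convex in $\tilde f$. Averaging $\tilde f$ therefore gives an invariant Nakano positive metric.
\end{proof}

The results in the overview now follow quickly.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{pro:easy} gives (a)~$\Rightarrow$~(b)~$\Rightarrow$~(c). Together with Proposition~\ref{pro:unbroken}, it shows that (c) makes the parliament unbroken for every sufficiently small generic $D$. Some such $D$ is ample, so (c) implies~(d). Theorem~\ref{thm:metric} shows that (d) implies~(a), with an invariant metric.
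\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:projective}]
If $\cE$ is Nakano positive, then so is $\cE(j)$ for $j \geq 0$, and Nakano's theorem applies. Conversely, $\sZ$ consists of the bundles $\cO_{\PP^d}(j)$ with $-d-1 \leq j \leq 0$, so the stated vanishing includes condition~(c).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:formal}]
Condition~(c) involves finitely many cohomology groups, so it is Zariski open by semicontinuity. By \eqref{eq:cech}, these groups are computed from the filtrations by linear algebra. The complex for a given weight depends only on the cell containing that weight in a finite rational hyperplane arrangement. Since the cohomology is finite-dimensional, only the lattice points in bounded cells can contribute. The computation is thus finite, and it commutes with automorphisms of $\CC$. This proves~(i).

For~(ii), Proposition~\ref{pro:easy} shows that $\cE_0, \dotsc, \cE_k$ satisfy~(c), and the exact sequence passes this vanishing to $\cE$. For~(iii), one direction is \eqref{eq:pullback}. If $\pi_m^*\cE$ is Nakano positive, then the vanishing in~(b) holds for $\cE$ along the multiples of $m$. This is all that the proof of (b)~$\Rightarrow$~(c) requires.
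\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
One direction is Proposition~\ref{pro:unbroken}. Suppose that the parliament of $\cE\langle -D \rangle$ is unbroken. Choose an integral divisor $A$ such that $A + \sum_i x_i D_i$ is ample whenever $0 \leq x_i \leq 1$. Put $A_m := A - \lfloor mD \rfloor$ and $\cG_m := \pi_m^*\cE \otimes \cO_X(A_m)$. The divisor $A_m + mD$ is ample, and the filtrations of $\cG_m\langle -A_m - mD \rangle$ are $F^i(x/m)$. Their parliament is a dilate of the given one, so Theorem~\ref{thm:metric} shows that $\cG_m$ is Nakano positive. By Proposition~\ref{pro:easy}, it is totally acyclic. Rescaling, we see that $\cE\langle -D^{(m)} \rangle$ is totally acyclic, where $D^{(m)} = \sum_i \delta_i^{(m)} D_i := -A_m/m$ converges to $D$.

Fix $\uu \in M_\RR$. Since $D$ is generic, there are points $\uu^{(m)}$ converging to $\uu$ such that $\langle \uu^{(m)}, \vv_i \rangle + \delta_i^{(m)} = \langle \uu, \vv_i \rangle + \delta_i$ for all $i \in S(\uu)$. For large $m$, the complex of $\cE\langle -D^{(m)} \rangle$ at $\uu^{(m)}$ equals $C^\bullet(\uu)$. Hence, $\cE\langle -D \rangle$ is totally acyclic. When $-1 < \delta_i \leq 0$ for all $i$ and $\uu \in M$, the complex $C^\bullet(\uu)$ computes $H^q(X,\cE)_\uu$, which gives the last assertion.
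\end{proof}

\end{document}
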